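# The Equational Logic of Von Neumann Algebras

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

**1 I** Which laws do the projections of a von Neumann algebra obey? Birkhoff and von Neumann [1] proposed to treat the closed subspaces of a Hilbert space as propositions, with intersection $\cap$, closed span $\cup$ and orthocomplement $(\,\cdot\,)^\perp$ as connectives. The distributive law then fails, and in infinite dimensions so does the modular law. The orthomodular law survives, but it is not the whole story: Day's orthoarguesian law and the equations of Godowski and of Mayet hold in every Hilbert space without following from it (see [12, 14]). To my knowledge it has remained open whether the set of all such laws is decidable, or even whether some proof system enumerates it. For the history see [3, 5, 10, 14].

The same question underlies A.A. Westerbaan's thesis [19], which searches the category of von Neumann algebras for axioms with which to reason about quantum computation. Two operations are prominent there: the *ceiling* $\lceil a\rceil$, which turns a predicate into a sharp one, and the *sequential product* $p\ast q=\sqrt p\,q\sqrt p$, which describes measurement. Rules such as
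$$\lceil pqp\rceil=p\cap(p^\perp\cup q),\qquad \lceil a^*ba\rceil=\lceil a^*\lceil b\rceil a\rceil$$
(for projections $p,q$ and positive $b$) are proved one at a time [19, 58 IV, 60 VII]. One would like to have all the rules at once.

**II** This paper has two main results.

1. There is an algorithm that decides whether an equation or inequality built from sums, products, adjoints, scalars and ceilings holds in all von Neumann algebras (10 IV). In particular, **the equational theory of the ortholattice of closed subspaces of an infinite-dimensional Hilbert space is decidable** (10 VI).
2. Once the square root or the sequential product is added, the valid equations form a $\Pi^1_1$-hard set (12 II, 13 I). So no recursively enumerable system of axioms and finitary rules derives exactly these equations.

**III Earlier work** Dunn, Hagge, Moss and Wang [4] observed that the logic of each $\mathbb C^n$ is decidable, by Tarski's theorem. Herrmann [9] and Harding [6] proved decidability of the laws common to all finite dimensions, which are also the laws of the type $\mathrm{II}_1$ factors [9]. Herrmann and Ziegler [10] studied the complexity of these problems. All these lattices are modular. In the other direction, Fritz [5] deduced from a theorem of Slofstra [17] that *implications* between equations are undecidable for infinite-dimensional Hilbert space. That does not settle the case of equations. For expressions without ceilings, the first result reduces to the Gram matrix method of Helton [8] and McCullough [13].

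**IV** In finite dimensions a vector of $p\cup q$ is a sum of two *witnesses*, one in $p$ and one in $q$. A counterexample to a law thus needs only a bounded number of vectors, and the known decision procedures rest on this. In infinite dimensions there are only approximate witnesses, infinitely many of them, and their norms may be unbounded.

Take the modular law, $(p\cup q)\cap r=p\cup(q\cap r)$ for $p\leq r$. A counterexample is a unit vector $x$ that lies in $r$, in $p^\perp$, in $p\cup q$ and in $q^\perp\cup r^\perp$. Write $x=a+b+\varepsilon=c+d+\varepsilon'$ with $a,b,c,d$ in $p,q,q^\perp,r^\perp$, respectively, and small errors $\varepsilon,\varepsilon'$. Then
$$1=\langle x-a,x\rangle=\langle\varepsilon,c\rangle+\langle x-a,\varepsilon'\rangle .$$
So the errors cannot both vanish. There is no contradiction, because the witnesses chosen last can be so large that they see the earlier error.

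We'll show that this is all that can happen. Witnesses that are forced to stay bounded converge, and can be replaced by their limits. The inner products of the other witnesses are subject only to *linear* equations, because positivity can be restored afterwards by adding very large solutions from elsewhere. These linear equations depend only on the order in which the witnesses are chosen, and so there are essentially finitely many of them.

**V Conventions** Paragraphs are numbered as in [19], so that this one is 1 V. Hilbert spaces are complex, and inner products and sesquilinear forms are linear in the second argument. For a projection $p$ we write $x\in p$ when $px=x$. Besides basic operator theory, the first result uses only Tarski's theorem [18] that the first-order theory of the ordered field $\mathbb R$ is decidable. The second uses two classical theorems on computability, recalled in 12 I.

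## 2 Expressions

### 2.1 Definition and Examples

**2 I Definition** For an element $a$ of a von Neumann algebra, let $\lceil a\rceil$ be the least projection $p$ with $pa=a$. For positive $a$ this is the ceiling, and in general it is the range projection of [19, 59 I]. In $\mathscr B(\mathscr H)$ it is the projection onto the closure of the range of $a$ [19, 59 VII].

An **expression** is built from variables and constants in $\mathbb Q+i\mathbb Q$ by the operations $s+t$, $st$, $t^*$ and $\lceil t\rceil$. Each variable is declared either **free**, ranging over the whole algebra, or **bounded**, ranging over the unit ball. We call $t\geq0$ **valid** when it holds in every von Neumann algebra for all values of the variables.

**II Examples** An equation $s=t$ amounts to $-(s-t)^*(s-t)\geq0$. An arbitrary projection can be written $\lceil X\rceil$, and an arbitrary effect $X^*X$ with $X$ bounded. For projections $p,q$ and any $a$ we have
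$$p^\perp=1-p,\qquad p\cup q=\lceil p+q\rceil,\qquad p\cap q=(p^\perp\cup q^\perp)^\perp,\qquad \ker a=\lceil a^*\rceil^\perp .$$
The floor of an effect is an expression too, and so is the action $f^\diamond(p)=\lceil a^*pa\rceil$ of the pure map $f=a^*(\,\cdot\,)a$ from [19, 101 I].

**III Lemma** Let $\mathscr L$ be an infinite-dimensional Hilbert space. Then $t\geq 0$ is valid iff it holds in $\mathscr B(\mathscr L)$ for all values of the variables.

**IV** *Proof* Suppose $t\geq0$ fails in some von Neumann algebra. That algebra is a von Neumann subalgebra of some $\mathscr B(\mathscr H)$ [19, 48 VIII], with the same ceilings [19, 56 I]. So $\langle x,tx\rangle\notin[0,\infty)$ for some $x\in\mathscr H$. The least closed subspace $\mathscr K$ that contains $x$ and reduces the values of the variables is separable. Restriction to $\mathscr K$ commutes with all our operations, and so does $a\mapsto a\otimes1$. Hence $t\geq0$ fails in $\mathscr B(\mathscr K\otimes\mathscr L)\cong\mathscr B(\mathscr L)$. ∎

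### 2.2 Reduction to Projections

**3 I** It is convenient to have only one kind of variable. A **projection expression** is formed like an expression, except that its variables range over projections and that one real parameter $\lambda$ may occur as a constant.

**II Lemma** From an expression $t$ one can compute a projection expression $t_\lambda$ such that $t\geq0$ is valid iff $t_\lambda\geq0$ for all $\lambda>0$ and all projections on all Hilbert spaces.

**III** *Proof* Take projection variables $e$, $p'$, and $p_X$ for each variable $X$ of $t$. Put $s'=2p'-1$ and $s_X=2p_X-1$. To get $t_\lambda$, replace in $t$ each constant $c$ by $ce$, each bounded $X$ by $e\,s_Xs'e$, and each free $X$ by $\lambda\, e\,s_Xs'e$. The value of $t_\lambda$ is a value of $t$ in the corner $e\mathscr B(\mathscr H)e$, which gives one direction.

For the other, let $a$ be a contraction on $\mathscr K$, and put
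$$y=\begin{pmatrix}0&a\\a^*&0\end{pmatrix}\ \text{on }\mathscr K^2,\qquad s=\begin{pmatrix}y&\sqrt{1-y^2}\\ \sqrt{1-y^2}&-y\end{pmatrix}\ \text{on }\mathscr K^4 .$$
Then $s$ is a self-adjoint unitary. Let $e$ project onto the first summand of $\mathscr K^4$, and let $s'$ swap the first two summands. Then $ess'e$ acts as $a$ on the first summand. So every value of $t$ in $\mathscr B(\mathscr K)$ occurs as a value of $t_\lambda$ once $\lambda$ is large enough. ∎

## 3 Systems

### 3.1 Definition

**4 I** To say that $x\in p\cup q$ is to say that $x$ is a limit of sums of vectors that satisfy simpler conditions. A system records a nested statement of this kind.

Fix $k\geq1$. A **model** is a Hilbert space $\mathscr H$ with projections $P_1,\dots,P_k$ on it. The symbols $P_i$ and $P_i^\perp$ are called **literals**. The direct sum of two models is a model in the obvious way.

**II Definition** A **system** is a finite rooted tree in which every vertex $T$ carries

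1. a finite-dimensional Hilbert space $V_T$;
2. a subspace $V_T^\ell\subseteq V_T$ for each literal $\ell$; and,
3. unless $T$ is the root, a subspace $B_T\subseteq V_T$ and a linear map $\beta_T$ from $B_T$ to the space of the parent of $T$.

We use the same letter for a vertex and for the system formed by it and its descendants. The norm of $V_T$ only serves to state estimates.

A **solution** of a system $S$ in a model $\mathscr H$ is, recursively, a linear map $v\colon V_S\to\mathscr H$ such that

- $va\in\ell$ for every literal $\ell$ and $a\in V_S^\ell$, and
- for every child $T$ of $S$ there are solutions $w_1,w_2,\dots$ of $T$ in $\mathscr H$ with $w_nb\to v\beta_Tb$ for all $b\in B_T$.

The **Gram cone** $\mathcal G(S)$ is the set of forms $(a,a')\mapsto\langle va,va'\rangle$, where $v$ ranges over the solutions of $S$ in all models. The **null space** $N_S$ is the intersection of the kernels of these solutions.

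**III** By induction on the height, the solutions in a given model form a vector space. Likewise, if $v$ and $v'$ are solutions in $\mathscr H$ and $\mathscr H'$, then $v\oplus v'\colon a\mapsto(va,v'a)$ is a solution in $\mathscr H\oplus\mathscr H'$. Hence $\mathcal G(S)$ is a convex cone. Since $V_S$ is finite dimensional, some finite direct sum of solutions has kernel exactly $N_S$.

### 3.2 Graphs

**5 I Definition** Let $R$ assign to every model $\mathscr H$ a linear subspace $R(\mathscr H)\subseteq\mathscr H^d$. A system $S$ with linearly independent $a_1,\dots,a_d\in V_S$ **describes** $R$ when, in every model,
$$R(\mathscr H)=\{\,(va_1,\dots,va_d)\colon\ v\text{ is a solution of }S\text{ in }\mathscr H\,\}.$$

**II Lemma** The graph of a projection expression in $P_1,\dots,P_k$ is described by a system. Its tree and dimensions, the matrices of the maps $\beta_T$, and spanning vectors for its subspaces can be computed from the expression, with entries that are polynomials in $\lambda$.

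**III** *Proof* The relations "$x\in\mathscr H$" and "$x\in\ell$" are described by systems with one vertex. The described relations are closed under the following operations.

- *Products.* Merge the two roots, taking the direct sums of their spaces and subspaces, and keep the children of both.
- *Imposing a linear equation $\sum_j c_jx_j=0$.* Add $\sum_jc_ja_j$ to the spanning vectors of both $V_S^{P_1}$ and $V_S^{P_1^\perp}$.
- *Existential quantification.* Drop one of the $a_j$.
- *Closure in $\mathscr H^d$.* Add a new root with space $\mathbb C^d$ and zero subspaces. Its only child is $S$, with $B_S$ the span of the $a_j$ and $\beta_Sa_j$ the $j$-th basis vector.

The first three together give conjunctions. We now describe the graphs of $t$ and $t^*$ simultaneously, by induction on $t$. Constants, sums, products and adjoints are immediate. For the remaining cases note that
$$y=P_ix\iff y\in P_i\ \text{ and }\ x-y\in P_i^\perp,$$
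$$y=\lceil t\rceil x\iff y\in\overline{\{tz\colon z\in\mathscr H\}}\ \text{ and }\ t^*(x-y)=0,$$
and that $P_i$ and $\lceil t\rceil$ are self-adjoint. ∎

### 3.3 Tightness

**6 I** The problem is now to compute Gram cones. We first separate the witnesses that must stay bounded from those that need not. This step is similar in spirit to facial reduction in convex programming [2].

**II Definition** Given a system $T$ and a subspace $B\subseteq V_T$, let $\hat B$ be the set of $a\in V_T$ for which
$$\sup\{\,\|wa\|\colon\ w\text{ is a solution of }T\text{ in some model, and }\|w|_B\|\leq1\,\}<\infty .$$
A system is **tight** when $\hat B_T=B_T$ for every vertex $T$ other than the root.

**III** Note that $\hat B$ is a subspace containing $B$ and $N_T$. By scaling and finite dimensionality there is a constant $C$ with $\|w|_{\hat B}\|\leq C\|w|_B\|$ for all solutions $w$. In particular, applying the operation to $\hat B$ gives $\hat B$ again.

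**IV Proposition** For every system $S$ there is a tight system $S^\sharp$ with $V_S\subseteq V_{S^\sharp}$ such that, in every model, the solutions of $S$ are precisely the restrictions of the solutions of $S^\sharp$.

**V** *Proof* We use induction on the height. First replace every child $T$ of $S$ by $T^\sharp$, keeping $B_T$ and $\beta_T$. This does not change the solutions of $S$, so we may assume that each child, regarded as a system in its own right, is tight.

Let $V_{S^\sharp}=V_S\oplus\bigoplus_TV_T$, where $T$ ranges over the children of $S$, and write $\kappa_T$ for the inclusion of $V_T$. Keep the subspaces $V_S^\ell$, and impose, as in 5 III, the equations
$$v\beta_Tb=v\kappa_Tb\qquad(b\in B_T).$$
Attach each child $T$ by the subspace $\hat B_T$ and the map $\kappa_T|_{\hat B_T}$. The resulting system is tight by III, and its solutions clearly restrict to solutions of $S$.

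Conversely, let $v$ be a solution of $S$, and let $w_n$ be solutions of a child $T$ with $w_n|_{B_T}\to v\beta_T$. The differences $w_n-w_m$ are solutions, so $w_n|_{\hat B_T}$ converges by III. Define $v$ on $\kappa_T\hat B_T$ by this limit, and extend it linearly to $\kappa_TV_T$ in any way. Doing this for each child gives a solution of $S^\sharp$. ∎

**VI** Tightness says that every direction outside $B_T$ is unbounded. By convexity, these directions can all be made large at once.

**VII Lemma** Let $T$ be a system, and let $V_T=B\oplus U$ with $\hat B=B$. For all $\delta,R>0$ there is a solution $z$ of $T$, in some model, with $\|z|_B\|\leq\delta$ and $\|zu\|\geq R\|u\|$ for all $u\in U$.

**VIII** *Proof* We may assume $U\neq0$. Identify forms on $U$ with operators, and consider the non-empty convex set
$$\mathcal K=\{\,G|_U\colon\ G\in\mathcal G(T),\ \ G(b,b)\leq\delta^2\|b\|^2\text{ for all }b\in B\,\}.$$
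If the lemma fails, $\mathcal K$ misses the open convex set of self-adjoint $F$ for which $F-R^2$ is positive definite. So there is a self-adjoint $\varrho\neq0$ with $\operatorname{tr}(\varrho K)\leq\operatorname{tr}(\varrho F)$ for all $K\in\mathcal K$ and all such $F$. The right-hand side is thus bounded below, which forces $\varrho\geq0$.

Let $u\in U$ be an eigenvector of $\varrho$ with positive eigenvalue. As every $K\in\mathcal K$ is positive, $K(u,u)$ is bounded on $\mathcal K$. Hence $u\in\hat B=B$, a contradiction. ∎

## 4 Certificates

### 4.1 Definition

**7 I** We'll show that a positive form lies in the Gram cone of a tight system iff it has a *certificate*, which is a solution to a finite system of linear equations. Fix a system $S$ of height $h$ until the end of paragraph 9.

**II Definition** A **schedule** consists of a non-empty initial segment $I$ of $\{0,1,2,\dots\}$, a vertex $T_n$ of $S$ for each $n\in I$, with $T_0=S$, and for each $n>0$ a **parent** $n^-<n$ such that $T_n$ is a child of $T_{n^-}$.

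Think of it as a plan: at time $n$ we choose a solution of $T_n$ that approximates the one chosen at time $n^-$. With a schedule we associate the algebraic direct sum
$$\mathcal V=\bigoplus_{n\in I}V_{T_n},$$
and write $a_n$ for the copy of $a\in V_{T_n}$ in the $n$-th summand. The **errors** at time $n>0$ are the vectors
$$r_n(b)=b_n-(\beta_{T_n}b)_{n^-}\qquad(b\in B_{T_n}).$$

Given times $m,n$, delete all times other than $m$, $n$ and their ancestors, and renumber the rest in increasing order. The resulting schedule, with the positions of $m$ and of $n$ marked, is the **pattern** $[m,n]$. A pattern has at most $2h+1$ times, so there are only finitely many patterns.

**III Definition** Let $G$ be a positive semidefinite form on $V_S$. Suppose that for each pattern $[m,n]$ we are given a sesquilinear form $\Gamma_{[m,n]}$ on $V_{T_m}\times V_{T_n}$. For every schedule this defines a sesquilinear form $\Gamma$ on $\mathcal V$, by $\Gamma(a_m,a'_n)=\Gamma_{[m,n]}(a,a')$.

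We call this family a **certificate** for $G$ when, for every schedule, $\Gamma$ is hermitian and

1. $\Gamma(a_0,a_0')=G(a,a')$;
2. $\Gamma(a_n,\,\cdot\,)=0$ for $a\in N_n$, where $N_0=\{a\colon G(a,a)=0\}$ and $N_n=N_{T_n}$ for $n>0$;
3. $\Gamma(a_m,a'_n)=0$ for $a\in V_{T_m}^{P_i}$ and $a'\in V_{T_n}^{P_i^\perp}$;
4. $\Gamma(a_m,r_n(b))=0$ for $m<n$, and $\Gamma(r_n(b),r_n(b'))=0$.

**IV Warning** The form $\Gamma$ need not be positive. By condition 4 an error has length zero and is orthogonal to everything earlier, yet it may have a non-zero inner product with a later witness, as in 1 IV.

**V Remark** Each instance of these conditions involves only two times and their parents. Deleting times that are not ancestors of these two leaves the relevant patterns unchanged. So it suffices to check the conditions on the finitely many schedules with at most $2h+1$ times.

### 4.2 From Solutions to Certificates

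**8 I Proposition** Every $G\in\mathcal G(S)$ has a certificate.

**II** *Proof* Let $G$ be the form of a solution $v$ in $\mathscr H$. For every vertex, every solution $w$ of it in $\mathscr H$, and every child $T$ of it, fix solutions $w^{T,1},w^{T,2},\dots$ of $T$ with $w^{T,j}|_{B_T}\to w\beta_T$.

Given a schedule on $\{0,\dots,M\}$ and positive integers $j_1,\dots,j_M$, put
$$v_0=v,\qquad v_n=(v_{n^-})^{T_n,\,j_n}.$$
Then $v_n$ is a solution of $T_n$. It depends only on those $j_m$ for which $m$ is $n$ or an ancestor of $n$.

Extend $\lim$ from the convergent real sequences to a linear functional on *all* real sequences, and let $\operatorname{LIM}$ be its complexification. We do not ask that it be positive. Define
$$\Gamma(a_m,a'_n)=\operatorname{LIM}_{j_1}\operatorname{LIM}_{j_2}\cdots\operatorname{LIM}_{j_M}\ \langle v_ma,\,v_na'\rangle ,$$
where the last index is eliminated first. Since $\operatorname{LIM}$ sends a constant sequence to its value, indices on which the inner product does not depend may be dropped. So the right-hand side depends only on $a$, $a'$ and the pattern $[m,n]$.

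Hermiticity and conditions 1–3 of 7 III hold for every choice of the $j$'s, and are preserved by $\operatorname{LIM}$. For condition 4, let $x=v_nb-v_{n^-}\beta_{T_n}b$, and define $x'$ likewise from $b'$. For $m<n$ the numbers $\langle v_ma,x\rangle$ and $\langle x,x'\rangle$ do not depend on $j_{n+1},\dots,j_M$. With $j_1,\dots,j_{n-1}$ fixed they tend to $0$ as $j_n\to\infty$, because $v_ma$ stays fixed while $x,x'\to0$. So $\operatorname{LIM}_{j_n}$ annihilates both. ∎

### 4.3 From Certificates to Solutions

**9 I Theorem** If $S$ is tight, then $\mathcal G(S)$ consists exactly of the positive semidefinite forms that have a certificate.

**II** *Proof* One inclusion is 8 I. For the other, let $\Gamma$ be a certificate for $G$. By dovetailing, choose a schedule such that for every time $m$ and every child $T$ of $T_m$ there are infinitely many $n$ with $n^-=m$ and $T_n=T$. (If $S$ has no children, the schedule is just $\{0\}$.) Let $\mathcal V_n$ be the sum of the summands of $\mathcal V$ up to time $n$, and let $\mathcal N_n\subseteq\mathcal V_n$ be the sum of the copies of $N_0,\dots,N_n$.

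We'll make $\Gamma$ positive by adding the Gram form of some true solutions. We construct models $\mathscr H_0\subseteq\mathscr H_1\subseteq\cdots$, each a direct summand of the next, and solutions $w_n$ of $T_n$ in $\mathscr H_n$, starting with $w_0=0$. Put $w(a_n)=w_na$ and
$$Q(\xi,\eta)=\Gamma(\xi,\eta)+\langle w\xi,w\eta\rangle .$$
Both terms vanish when $\xi$ or $\eta$ lies in $\mathcal N_n$. We'll arrange that

- (a) $Q$ is positive definite on $\mathcal V_n/\mathcal N_n$, and
- (b) $\|w\,r_n(b)\|^2\leq 3\|b\|^2/n^2$ for $n>0$ and $b\in B_{T_n}$.

For $n=0$, property (a) holds by the definition of $N_0$.

**III** *(The step)* Suppose $w_0,\dots,w_{n-1}$ have been chosen. Write $T=T_n$, $m=n^-$ and $E=\mathcal V_{n-1}/\mathcal N_{n-1}$, and give $E$ any norm. Tightness gives $N_T\subseteq B_T$, so we may write
$$B_T=N_T\oplus B',\qquad V_T=B_T\oplus U .$$
Every element of $\mathcal V_n/\mathcal N_n$ is then uniquely of the form
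$$\xi=e+r_n(b)+u_n\qquad(e\in E,\ b\in B',\ u\in U).$$
We take $w_n=y\oplus c\oplus z$, where $y$ is a solution of $T$ in $\mathscr H_{n-1}$, and $c$ and $z$ are solutions of $T$ in two new models. The model $\mathscr H_n$ is the direct sum of these three. Then $Q(\xi,\xi)=Q'(e,b,u)+\|z(b+u)\|^2$, where
$$Q'(e,b,u)=\Gamma(\xi,\xi)+\|we+(yb-w_m\beta_Tb)+yu\|^2+\|c(b+u)\|^2 .$$
We choose $c$, $y$ and $z$ in that order.

First, by 4 III and scaling, choose $c$ with kernel $N_T$ and $\|c\|\leq1/n$.

Next, consider the case $u=0$. Condition 4 of 7 III then gives $\Gamma(\xi,\xi)=\Gamma(e,e)$. So as $y|_{B_T}$ tends to $w_m\beta_T$, the quadratic form $Q'(e,b,0)$ tends to
$$Q(e,e)+\|cb\|^2 ,$$
which is positive definite on the finite-dimensional space $E\oplus B'$. Since $w_m$ is a solution of the parent of $T$ in $\mathscr H_{n-1}$, we can choose $y$ such that $Q'(e,b,0)$ is positive definite and $\|y|_{B_T}-w_m\beta_T\|\leq1/n$.

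Now $Q'$ is a fixed quadratic form that is positive definite on $E\oplus B'$. Hence there are $\mu,C>0$ with
$$Q'(e,b,u)\ \geq\ \mu\,(\|e\|^2+\|b\|^2)-C\|u\|^2 .$$
Pick $0<\delta\leq1/n$ with $\delta^2<\mu$, pick $R>0$ with $R^2>2C$, and take $z$ from 6 VII. As
$$\|z(b+u)\|^2\ \geq\ \tfrac12\|zu\|^2-\|zb\|^2\ \geq\ \tfrac12R^2\|u\|^2-\delta^2\|b\|^2,$$
we get (a). For $b\in B_T$, each of the three components of $w\,r_n(b)=(yb-w_m\beta_Tb,\ cb,\ zb)$ has norm at most $\|b\|/n$, which gives (b).

**IV** *(The model)* By (a), $Q$ is positive semidefinite on $\mathcal V$. Let $\mathscr H$ be the associated Hilbert space, and let $\iota_n\colon V_{T_n}\to\mathscr H$ send $a$ to the class of $a_n$. Let $P_i$ be the projection onto the closed span of all the spaces $\iota_nV_{T_n}^{P_i}$.

Both terms of $Q$ satisfy condition 3 of 7 III: the first by assumption, and the second because any two of the $w_n$ are solutions in a common model. Hence $\iota_n$ maps $V_{T_n}^{P_i^\perp}$ into $P_i^\perp$. Moreover, condition 4 and (b) give
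$$\|\iota_nb-\iota_{n^-}\beta_{T_n}b\|^2=Q(r_n(b),r_n(b))=\|w\,r_n(b)\|^2\leq3\|b\|^2/n^2 .$$
It follows by induction on the height of $T_m$ that every $\iota_m$ is a solution of $T_m$. Indeed, for a child $T$ of $T_m$, the infinitely many $\iota_n$ with $n^-=m$ and $T_n=T$ are solutions of $T$ whose restrictions to $B_T$ converge to $\iota_m\beta_T$.

In particular $\iota_0$ is a solution of $S$. Its form is $G$, because $w_0=0$. ∎

### 4.4 Decidability

**10 I Definition** By a *formula* we mean a first-order formula of the ordered field $\mathbb R$, with complex numbers coded as pairs of reals. A **presentation** of a system depending on $\lambda$ consists of its tree, numbers $d_T$ with $V_T=\mathbb C^{d_T}$, and formulas with parameter $\lambda$ that define the subspaces $V_T^\ell$ and $B_T$ and the graphs of the $\beta_T$. The tree and the $d_T$ do not depend on $\lambda$.

**II Lemma** From a presentation of $S$ one can compute

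1. a formula that defines $\mathcal G(S)$, provided that $S$ is tight, and
2. a presentation of $S^\sharp$.

**III** *Proof* Both parts go by induction on the height.

For 1, every vertex $T$ other than the root is itself a tight system of smaller height. So we have formulas for $\mathcal G(T)$, and hence for
$$N_T=\{\,a\colon\ G(a,a)=0\text{ for all }G\in\mathcal G(T)\,\}.$$
A certificate consists of finitely many matrices, and by 7 V the conditions on it form a formula. Now apply 9 I.

For 2, inspect 6 V. The new dimensions are sums of the old ones. The only ingredients that are not given explicitly are the subspaces $\hat B_T$, where $T$ is already tight. By part 1 we have a formula for $\mathcal G(T)$, and $a\in\hat B_T$ iff
$$\exists C\ \ \forall G\in\mathcal G(T)\ \bigl[\ \bigl(\forall b\in B_T\ \ G(b,b)\leq\|b\|^2\bigr)\implies G(a,a)\leq C\ \bigr].\qquad ∎$$

**IV Theorem** There is an algorithm that, given an expression $t$, decides whether $t\geq0$ holds in all von Neumann algebras. The same goes for equations between expressions.

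**V** *Proof* Compute $t_\lambda$ as in 3 II. By 5 II, compute a presentation of a system $S$ and vectors $a,a'$ that describe its graph. By 6 IV the tight system $S^\sharp$ describes the same graph with the same vectors. An operator $s$ is positive iff $\langle x,sx\rangle\geq0$ for all $x$. Therefore $t\geq0$ is valid iff
$$\forall\lambda>0\quad\forall G\in\mathcal G(S^\sharp)\qquad G(a,a')\in[0,\infty).$$
By II this is a sentence about the real field that can be computed from $t$, and Tarski's algorithm decides it. Equations reduce to inequalities by 2 II. ∎

**VI Corollary** The ortholattice identities that hold for the closed subspaces of an infinite-dimensional Hilbert space form a decidable set. In particular they have a recursive axiomatisation.

**VII** *Proof* Combine IV with 2 II and 2 III. ∎

**VIII Remark** The proof also yields best constants. If all variables of $t$ are bounded, then $\lambda$ does not occur, and the set of possible values of $\|tx\|^2$ for $\|x\|\leq 1$ is
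$$\{\,G(a',a')\colon\ G\in\mathcal G(S^\sharp),\ G(a,a)\leq1\,\}.$$
This set is defined by a computable formula without parameters. So the supremum of $\|t\|$ over all von Neumann algebras is an algebraic number that can be computed from $t$.

**IX Remark** There is no conflict with Fritz's theorem [5]. A hypothesis such as $p\cup q=1$ makes demands on every vector, including the witnesses it produces, and so it leads to no tree of finite height.

## 5 The Square Root

### 5.1 Invariant Subspaces

**11 I** The height of our systems was finite because an expression applies each operator only a bounded number of times. A square root can test all powers of an operator at once. Let an **extended expression** be one in which we may also form $\sqrt{t_1^*t_1+\dots+t_n^*t_n}$.

**II Lemma** Let $h$ be a positive operator and $q$ a projection on a Hilbert space. Then $\sqrt{h+q^\perp}\,x=\sqrt h\,x$ iff $h^nx\in q$ for all $n\geq0$.

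**III** *Proof* (This use of the integral formula is familiar from Petz's analysis of equality in entropy inequalities [15].) From $\sqrt a=\frac1\pi\int_0^\infty\bigl(1-\mu(\mu+a)^{-1}\bigr)\mu^{-1/2}\,d\mu$ we get
$$\sqrt{h+q^\perp}-\sqrt h=\frac1\pi\int_0^\infty D_\mu\,\sqrt\mu\,d\mu,$$
where
$$D_\mu=(\mu+h)^{-1}-(\mu+h+q^\perp)^{-1}=(\mu+h+q^\perp)^{-1}\,q^\perp\,(\mu+h)^{-1}.$$
Each $D_\mu$ is positive and depends continuously on $\mu$. So the integral annihilates $x$ iff every $D_\mu$ does, that is, iff $q^\perp(\mu+h)^{-1}x=0$ for all $\mu>0$. This is an analytic function of $\mu>0$, and its expansion for $\mu>\|h\|$ has coefficients $(-1)^nq^\perp h^nx$. ∎

**IV Corollary** For a unitary $u$ and a projection $q$, the projection $\Box_uq$ onto
$$\{\,x\colon\ u^nx\in q\text{ for all }n\in\mathbb Z\,\}$$
is given by an extended expression in $u$ and $q$.

**V** *Proof* Put $h=(1+u)^*(1+u)$ and $q'=q\cap u^*qu$. Since $u^*=h-2-u$ and $u^2=(h-2)u-1$, the operators $h^n$ and $uh^n$ for $n\geq0$ have the same linear span as the $u^n$ for $n\in\mathbb Z$. So by II,
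$$\Box_uq=\ker\bigl(\sqrt{h+q'^\perp}-\sqrt h\,\bigr).\qquad ∎$$

### 5.2 Arithmetic

**12 I** We need two classical facts.

1. (Kleene; see [16, Ch. 16].) For every $\Pi^1_1$ set $A\subseteq\mathbb N$ there is a relation $m\to_em'$ on $\mathbb N$, computable in $(e,m,m')$, such that $e\in A$ iff there is no infinite path $0\to_em_1\to_em_2\to_e\cdots$.
2. (Davis, Putnam, Robinson and Matiyasevich; see [11].) Every recursively enumerable subset of $\mathbb Z^3$ is a projection of the set of integer zeros of a polynomial with integer coefficients.

**II Theorem** Every $\Pi^1_1$ subset of $\mathbb N$ is many-one reducible to the set of extended expressions $t$ for which $t=0$ holds in all von Neumann algebras. In particular, this set is not recursively enumerable, nor even arithmetical.

**III** *Proof* (Coding well-foundedness on a grid is a standard device for logics with iteration; see [7].) Given a polynomial $f\in\mathbb Z[n_1,\dots,n_d]$ with $d\geq2$, call $m'$ a *successor* of $m$ when $f(m,m',n_3,\dots,n_d)=0$ for some integers $n_3,\dots,n_d$. By I it suffices to compute from $f$ an extended expression $t$ that vanishes identically iff there is no infinite path of successors starting at $0$.

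**IV** *(The expression)* We use

- unitaries $u_1,\dots,u_d$, each of the form $(2p-1)(2p'-1)$ with new projections $p,p'$;
- self-adjoint elements $k_1,\dots,k_d$, each the real part of a variable; and
- projections $q_1,q_2$.

Write $\Box_i$ for $\Box_{u_i}$. Substituting $n_i=(\kappa_i^{-1}-1)/2$ in $f$ and clearing denominators gives a rational polynomial $F(\kappa_1,\dots,\kappa_d)$ that vanishes at $\kappa_i=1/(2n_i+1)$ iff $f(n)=0$. Evaluating its monomials in some fixed order, put
$$z=\ker F(k_1,\dots,k_d),\qquad z'=\ker(k_1-k_2),\qquad g=\Box_2\cdots\Box_d\ker(q_2^\perp z).$$
Let $r$ be the intersection of the kernels of the following elements, taken for both choices of sign:

1. $u_1u_2^{\pm1}-u_2^{\pm1}u_1$;
2. $k_iu_j^{\pm1}-u_j^{\pm1}k_i$ for $j\neq i$, and $k_iu_i^{\pm1}(1\pm2k_i)-u_i^{\pm1}k_i$;
3. $q_iu_j-u_jq_i$ for $i=1,2$ and $j\neq i$;
4. $(q_1-q_2)z'$;
5. $q_1^\perp g$.

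Finally, let
$$t\ =\ q_1^\perp\ \cap\ \Box_1\cdots\Box_d\,r\ \cap\ \textstyle\bigcap_i\ker(k_i-1).$$

**V** *(If there is no infinite path, then $t=0$)* Represent the algebra on a Hilbert space, and let $x\in t$. For $n\in\mathbb Z^d$ put $x_n=u_d^{n_d}\cdots u_1^{n_1}x$. The elements 1–5 annihilate every $x_n$.

If $j$ is the last index with $n_j\neq0$, then $x_n=u_j^{\pm1}x_{n'}$, where $n'$ is obtained by moving $n_j$ one step towards $0$. So by induction on $\sum_i|n_i|$, the elements in 2 give
$$k_ix_n=x_n/(2n_i+1).$$
Hence $F(k)$ and $F(k)^*$ multiply $x_n$ by the same real number. It follows that $zx_n=x_n$ when $f(n)=0$, and that $zx_n=0$ otherwise. Likewise $z'x_n=x_n$ when $n_1=n_2$. By induction on $|m'|$, the elements in 1 give
$$u_1x_{(m,m',0,\dots,0)}=x_{(m+1,m',0,\dots,0)} .$$

By 3 we have $x_n\in q_i$ iff $u_jx_n\in q_i$, for $j\neq i$. So whether $x_n\in q_1$ depends only on $n_1$. Using also the last display, whether $x_n\in q_2$ depends only on $n_2$. By 4 the two conditions agree when $n_1=n_2$. Thus there is a single set $Y\subseteq\mathbb Z$ with
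$$x_n\in q_i\iff n_i\in Y\qquad(i=1,2).$$

Suppose that all successors of $m$ lie in $Y$. For every $n$ with $n_1=m$ we then have either $zx_n=0$ or $zx_n=x_n\in q_2$. Hence $u_1^mx\in g$, and 5 gives $m\in Y$. So every integer outside $Y$ has a successor outside $Y$. As there is no infinite path from $0$, we must have $0\in Y$. Then $x$ lies in both $q_1$ and $q_1^\perp$, and $x=0$.

**VI** *(If there is an infinite path, then $t$ can be non-zero)* Let $Y$ be the set of integers not on the path. On $\ell^2(\mathbb Z^d)$ let $u_i$ be the shift by one in the $i$-th coordinate, which is the product of the reflections $n_i\mapsto1-n_i$ and $n_i\mapsto-n_i$. Let $k_i$ be multiplication by $1/(2n_i+1)$, and let $q_i$ be multiplication by the indicator of $n_i\in Y$.

The elements 1–4 are zero. The projection $g$ is the indicator of the $n$ for which all successors of $n_1$ lie in $Y$. No point of the path has this property, so $g\leq q_1$ and element 5 is zero too. Thus $r=1$, and the basis vector at the origin lies in $t$. ∎

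### 5.3 The Sequential Product

**13 I Corollary** Theorem 12 II remains true if, in place of the square root, we allow the sequential product $p\ast q=\sqrt p\,q\sqrt p$ of subexpressions whose values are always effects.

**II** *Proof* Square roots were used only in 11 V. Dividing both radicands there by $5$ does not change the kernel, so square roots of effects suffice.

Take new projections $p,q$, and put $s=2q-1$ and $e=p\cap sp^\perp s$. Then $e$ is orthogonal to $ses$, and so $ese=0$. For an effect $h\leq e$, the element $h'=h+ses$ is an effect with square root $\sqrt h+ses$. Therefore
$$2\,(h'\ast q)-h'=\sqrt{h'}\,s\,\sqrt{h'}=\sqrt h\,s+s\sqrt h ,$$
and hence $\sqrt h=e\,\bigl(2\,(h'\ast q)-h'\bigr)\,s$.

Now evaluate the expression from 12 IV in the corner of $e$: replace each variable $X$ by $eXe$, each constant $c$ by $ce$, and each square root by the formula above. Every von Neumann algebra $\mathscr A$ occurs as such a corner, namely in $M_2(\mathscr A)$ with $p$ the first diagonal matrix unit and $s$ the swap. So the new expression vanishes identically iff the old one does. ∎

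**III Remark** This is consistent with the axiomatisation in [19, 106 I]. That theorem singles out the sequential product among the operations on a given von Neumann algebra. It does not claim to derive its equations.

**14 I Conclusion** The laws of projections and ceilings in von Neumann algebras can be decided, and the laws they satisfy together with the sequential product cannot even be listed. Three questions remain. I have not determined the complexity of the decision problem, and the algorithm given here is certainly not practical. Theorem 10 IV supplies a recursive set of axioms but not an illuminating one. And I do not know whether decidability survives when $f^\diamond$ is admitted for arbitrary normal completely positive maps $f$.
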